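\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\prf}{\noindent\textsc{Proof.} }
\newcommand{\bs}{~$\blacksquare$\medskip}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Blow up for the stochastic Wave Equation]
{Blow up for the stochastic Wave Equation with multiplicative white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the equation $u_{tt}-u_{xx}=\sigma(u)\dot W$ on the
line, driven by space--time white noise. We first obtain global existence
when $\int^\infty dy/|\sigma(y)|$ diverges; we then show that, when this
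integral converges, every non--trivial solution blows up in finite time with
probability one. Both results are proved under mild regularity conditions on
the growth of $\sigma$. In particular, blow up occurs for $\sigma(u)=|u|^\alpha$
with any $\alpha>1$, which answers a question of Mueller and Richards, and it occurs for
$\sigma(u)=u\log^\gamma(e+|u|)$ exactly when $\gamma>1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\dot W$ be a space--time white noise on $[0,\infty[\times\R$, let
$\sigma:\R\to\R$ be locally Lipschitz, and consider the Cauchy problem
\begin{equation}\label{eq.main}
\begin{cases}
\partial_t^2u-\partial_x^2u=\sigma(u)\dot W & \text{in } [0,\infty[\times\R,\\
u(0)=u_0,\quad \partial_tu(0)=u_1 & \text{in } \R .
\end{cases}
\end{equation}
The data are deterministic, $u_0$ is absolutely continuous and
$u_0',u_1\in L^1(\R)$. For $z=(t,x)$, denote by
$$
\Delta(z)=\{(t',x'):\ t'\geq0,\ |x'-x|\leq t-t'\}
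$$
the backward light cone. As usual (see \cite{W86}, \cite{CN}), a solution is
a continuous adapted random field such that
\begin{equation}\label{eq.mild}
u(z)=I(z)+\frac12\int_{\Delta(z)}\sigma(u)\,dW,
\end{equation}
where $I$ is the free wave with data $(u_0,u_1)$. For each $x$ there is a
maximal random time $\zeta(x)\in\,]0,\infty]$ such that the solution exists in
the cones $\Delta(s,x)$, $s<\zeta(x)$. If $\zeta(x)$ is finite, then
$$
\lim_{s\nearrow\zeta(x)}\ \sup_{\Delta(s,x)}|u|=\infty .
$$
We want to determine the functions $\sigma$ for which this happens.

The deterministic counterpart of \eqref{eq.main} is
$\partial_t^2u-\partial_x^2u=|u|^p$, for which small solutions blow up for
every $p>1$ (see Kato \cite{K80}). For the heat equation with the noise term
$u^\alpha\dot W$, Mueller proved that solutions are global if $1\leq\alpha<3/2$
and blow up with positive probability if $\alpha>3/2$ (see \cite{M91},
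\cite{M00}).

Much less is known about \eqref{eq.main}. Mueller \cite{M97} obtained global
existence when $\sigma$ grows no faster than $|y|(\log|y|)^\gamma$ with
$\gamma<1/2$. Millet and Sanz--Sol\'e \cite{MS} extended results of this type
to equations with a superlinear drift and to higher dimensions. Mueller and
Richards \cite{MR} posed the problem of deciding whether a faster growth, such
as $\sigma(y)=|y|^\alpha$ for some $\alpha>1$, can make the solution blow up
with positive probability. The closest result we know is due to Gomez, Lee,
Mueller, Neuman and Salins \cite{GLMNS}, who proved blow up for the ordinary
equation $\ddot X=|X|^\alpha\dot B$, $\alpha>1$, as a first step towards this
problem. The non--existence theorems of Chow \cite{Ch} and of Foondun and
Nualart \cite{FN} concern equations with a superlinear drift, and it is the
drift that produces the singularity. To our knowledge, blow up caused by the
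noise alone has not been established for any $\sigma$.

To measure the growth of $\sigma$, fix a non--decreasing function
$\lambda:[0,\infty[\to[0,\infty[$, positive on $]0,\infty[$, and put
$\omega(y)=y\lambda(y)$. We always suppose that
\begin{equation}\label{eq.upper}
|\sigma(y)|\leq C\big(1+\omega(|y|)\big),\qquad y\in\R .
\end{equation}
We begin with an existence result.

\begin{teo}\label{teo.global}
If \eqref{eq.upper} holds and
\begin{equation}\label{eq.div}
\int_1^\infty\frac{dy}{\omega(y)}=\infty,
\end{equation}
then almost surely $\zeta(x)=\infty$ for all $x$.
\end{teo}

For the converse we need a matching lower bound and a doubling condition:
there are constants $c>0$ and $D\geq1$ such that
\begin{equation}\label{eq.lower}
|\sigma(y)|\geq c\,\omega(|y|),\qquad \lambda(2|y|)\leq D\lambda(|y|),
\qquad y\in\R .
\end{equation}
No sign condition is imposed on $\sigma$ or on the data. The main theorem is
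the following.

\begin{teo}\label{teo.blow}
Assume \eqref{eq.upper}, \eqref{eq.lower} and
\begin{equation}\label{eq.conv}
\int_1^\infty\frac{dy}{\omega(y)}<\infty .
\end{equation}
\begin{itemize}
\item[(a)] If $(u_0,u_1)\neq(0,0)$, then $\PP(\zeta(x)<\infty)=1$ for every $x$.
\item[(b)] If $u_0(x)\neq0$, then $\PP(\zeta(x)\leq s)>0$ for every $s>0$.
\end{itemize}
\end{teo}

Thus, under \eqref{eq.upper} and \eqref{eq.lower}, the Osgood condition
\eqref{eq.conv} is necessary and sufficient for blow up. It holds for
$|y|^\alpha$ and $|y|^{\alpha-1}y$ whenever $\alpha>1$. For
$y\log^\gamma(e+|y|)$, $\gamma\geq0$, the solution is global if $\gamma\leq1$
and blows up if $\gamma>1$.

The same criterion is valid on a circle. The proof of theorem
\ref{teo.global} covers that case. Moreover, the solution in a small cone has
the same law as on the line, so part (b) gives blow up with positive
probability before any prescribed time, provided $u_0\not\equiv0$. We do not
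prove that the probability of eventual blow up is one on the circle.

The obstacle to a blow--up proof is that the right side of \eqref{eq.main}
has no sign. Linear averages of $u$ are driven by martingales, and may return
to zero however large the noise has been. We take the general idea of a Kato--type argument from
Catania and Georgiev \cite{CG}, who treated a different loss of sign, that of the
fundamental solution in Schwarzschild metric. They derive a differential
inequality of Kato type for an integral functional. The inequality contains a
negative error term, which is shown to be dominated by the nonlinear term, and
a variant of Kato's lemma concludes the argument. Our functional is the
quadratic variation
$$
V(s)=\int_{\Delta(s,x)}\sigma(u)^2 ,
$$
and, in its simplest form, our inequality reads
\begin{equation}\label{eq.idea}
V'(s)\ \geq\ c\,\frac{\omega(\varepsilon)^2}{\Lambda}\,
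\big(V(s)-O(s)\big)_+^{1/2}.
\end{equation}
Here $\Lambda$ is a bound for $|\sigma(u)|$ in the cone. The error $O(s)$ is
the part of $V(s)$ carried by the light rays that leave the cone at a point
where $|u|\leq\varepsilon$. Along each of the two edges of the cone, $u-I$ is
a martingale, so $O(s)$ is an occupation time and It\^o's formula shows that
it is small. When $\varepsilon$ and $\sup|u|$ are both comparable to
$\sqrt V$, inequality \eqref{eq.idea} becomes
$(\sqrt V)'\geq c\,\omega(\sqrt V)$, which explains \eqref{eq.conv}. This
comparability fails at some random times, and the variant of Kato's lemma
given in lemma \ref{l.K} is designed to allow for them.

\section{Reformulation of the problem and global existence result}
\label{sec.reform}

By translation invariance, it is enough to study $\zeta=\zeta(0)$. In the
null coordinates
$$
a=t-x,\qquad b=t+x,
$$
the half--plane $t\geq0$ is $\Pi=\{a+b\geq0\}$ and
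$$
\Delta(a,b)=\{(a',b')\in\Pi:\ a'\leq a,\ b'\leq b\}.
$$
We normalize $W$ to have variance $da\,db$ and replace $\sigma$ by
$\sigma/\sqrt8$, which affects only the constants in our hypotheses. Then
\eqref{eq.mild} takes the form
\begin{equation}\label{eq.null}
u=I+N,\qquad N(z)=\int_{\Delta(z)}\sigma(u)\,dW .
\end{equation}
Let $\|I\|$ be the sum of $\sup_\Pi|I|$ and of the supremum of the total
variations of $I$ along the half--lines of $\Pi$ on which $a$ or $b$ is
constant. D'Alembert's formula shows that $\|I\|<\infty$ for our data. From
now on we allow in \eqref{eq.null} any deterministic continuous function $I$
with $\|I\|<\infty$.

Write $K_s=\Delta(s,s)$ for the cone with vertex $t=s$, $x=0$. Let
$\mathcal F_z$ be the completed $\sigma$--field generated by the noise in
$\Delta(z)$, and let $\mathcal G_s=\mathcal F_{(s,s)}$. A bounded measurable
random field $\phi$ will be called \emph{admissible} if $\phi(z)$ is
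$\mathcal F_z$--measurable for every $z$. We use the following properties of
$$
N_\phi(z)=\int_{\Delta(z)}\phi\,dW
$$
for admissible $\phi$ (see \cite{CW}, \cite{W86}).

The field $N_\phi$ has a continuous version. Along any deterministic
continuous path $z(\cdot)$ with non--decreasing coordinates, it is a
martingale for $\mathcal F_{z(\cdot)}$, with quadratic variation
$\int_{\Delta(z(\cdot))}\phi^2$. In particular, $N_\phi(z)=0$ almost surely on
the event that $\phi$ vanishes in $\Delta(z)$; we call this the \emph{local
property}. If $\phi$ vanishes in $K_{s_0}$, these statements remain true under
$\PP(\,\cdot\,|\,\Gamma)$ for any $\Gamma\in\mathcal G_{s_0}$ of positive
probability, because the noise outside $K_{s_0}$ is independent of
$\mathcal G_{s_0}$.

Let $\sigma_n$ be equal to $\sigma$ on $[-n,n]$ and constant on each of the
remaining half--lines. Picard iteration gives a unique global continuous
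solution $u_n$ of \eqref{eq.null} with $\sigma_n$ in place of $\sigma$, and
$\sigma_n(u_n)$ is admissible. If $n'>n$ and $\chi(z)$ is the indicator of
$\{\sup_{\Delta(z)}|u_n|\leq n\}$, the local property yields
\begin{equation}\label{eq.uniq}
\EE\big[\chi\,(u_n-u_{n'})^2\big](z)\leq
C\int_{\Delta(z)}\EE\big[\chi\,(u_n-u_{n'})^2\big].
\end{equation}
By Gronwall's lemma, $u_n=u_{n'}$ wherever $\chi=1$. Hence the $u_n$ define a
solution $u$ in the cones $K_s$, $s<\zeta$, where
$$
\zeta=\lim_{n\to\infty}\ \inf\Big\{s:\ \sup_{K_s}|u_n|\geq n\Big\}.
$$

For $k\in\Z$, introduce the $\mathcal G$--stopping times and the numbers
\begin{equation}\label{eq.Tk}
T_k=\inf\Big\{s:\ \sup_{K_s}|N|\geq2^k\Big\},\qquad
\delta_k=\frac1{\lambda(2^k)} .
\end{equation}
Then $T_k\nearrow\zeta$, and $T_k<T_{k+1}$ whenever $T_k$ is finite. Since
$\lambda$ is monotone, \eqref{eq.conv} is equivalent to
$\sum_{k\geq0}\delta_k<\infty$. We shall deduce theorem \ref{teo.blow} from
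the following quantitative statement.

\begin{teo}\label{teo.quant}
Assume \eqref{eq.upper}, \eqref{eq.lower} and \eqref{eq.conv}. Let $k_0\in\Z$
and $C_0>0$ satisfy
\begin{equation}\label{eq.C0}
1+\|I\|\leq C_02^{k_0}.
\end{equation}
Then there is a random variable $Y\geq0$ such that
$$
\zeta\leq2T_{k_0}+Y,\qquad \EE Y\leq C\sum_{k\geq k_0}\delta_k ,
$$
where $C$ depends only on $\sigma$, $\lambda$ and $C_0$.
\end{teo}

We close this section with the existence result, for which we return to the
variables $(t,x)$. The exponentially weighted moment estimate below is a
familiar tool for Lipschitz $\sigma$ (see \cite{CJKS}); we apply it with a
Lipschitz constant that increases in time.

\medskip
\noindent\textsc{Proof of theorem \ref{teo.global}.}
Replacing $\lambda$ by $\max(\lambda,1)$, we may suppose $\lambda\geq1$. Fix
$S>0$; constants may depend on $S$, $\sigma$, $\lambda$ and the data. Put
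$$
L_j=2^{2^j},\qquad \lambda_j=\lambda(L_j).
$$
The integral of $1/\omega$ over $[L_j,L_{j+1}]$ is at most $2^j/\lambda_j$,
so $\sum2^j/\lambda_j=\infty$. The indices with $\lambda_j>4^j$ make a finite
contribution to this series. Therefore, for any $j_0$, it still diverges when
restricted to
$$
J=\{j\geq j_0:\ \lambda_j\leq4^j\}.
$$
Given $\kappa>0$, divide $[0,\infty[$ into consecutive intervals $E_j$,
$j\in J$, of length $\kappa2^j/\lambda_j$. Let $v$ solve \eqref{eq.mild} with
$\sigma$ replaced by $\sigma_{L_j}$ for $t\in E_j$. Define the non--decreasing
function $\mu$ by $\mu(t)=\lambda_j$ on $E_j$. By \eqref{eq.upper}, the
coefficient of the noise is at most $C\mu(t)(1+|v|)$.

The function $g(t)=\sup_x\big\|1+|v(t,x)|\big\|_{L^8(\PP)}^2$ is bounded on
$[0,S]$. The inequalities of Burkholder and Minkowski give
$$
g(t)\leq C_1+C_1\int_0^t(t-t')\mu(t')^2g(t')\,dt',\qquad t\leq S,
$$
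with $C_1$ independent of $\kappa$ and $j_0$. Set $\beta=\sqrt{2C_1}$ and
$w(t)=\exp(\beta\int_0^t\mu)$. As $\mu$ is non--decreasing, two integrations
show that
$$
\int_0^t(t-t')\mu(t')^2w(t')\,dt'\leq\beta^{-2}w(t).
$$
Hence $g\leq2C_1w$ on $[0,S]$. For $t\leq\sup E_j$ we have
$\int_0^t\mu\leq\kappa2^{j+1}$. Choosing $\kappa=(\log2)/(2\beta)$, we find
$$
g(t)\leq2C_1L_j\qquad\text{for } t\leq\min(S,\sup E_j).
$$

If $z,z'$ lie in this range of times, the symmetric difference of $\Delta(z)$
and $\Delta(z')$ has area at most $C|z-z'|$. Another application of
Burkholder's inequality gives
$$
\|(v-I)(z)-(v-I)(z')\|_{L^8(\PP)}\leq C4^jL_j^{1/2}|z-z'|^{1/2}.
$$
By Kolmogorov's criterion, the supremum of $|v-I|$ over these times and over
$|x|\leq S$ has expectation at most $C4^jL_j^{1/2}$. Take $j_0$ so large that
$L_{j_0}\geq2\sup|I|$. Outside an event of probability
$$
C\sum_{j\geq j_0}4^jL_j^{-1/2},
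$$
we then have $|v(t,x)|<L_j$ whenever $t\in E_j\cap[0,S]$, $j\in J$ and
$|x|\leq S$. In this case no truncation is active in $K_S$, and the argument of
\eqref{eq.uniq} shows that $v=u$ there. Letting $j_0\to\infty$, we get
$\PP(\zeta\leq S)=0$. Since $S$ is arbitrary and the cones $K_S$ exhaust the
half--plane, the theorem follows.

On a circle, $\one_{\Delta(z)}$ is replaced by its periodization. For
$t\leq S$ this changes only the constants in the two applications of
Burkholder's inequality.\bs

\section{Blow up with probability one}\label{sec.as}

In this section we prove theorem \ref{teo.quant} and part (a) of theorem
\ref{teo.blow}. The constants depend only on $\sigma$, $\lambda$, $C_0$ and,
where indicated, on an exponent $r$. For $s<\zeta$ we set
\begin{equation}\label{eq.V}
V(s)=\int_{K_s}\sigma(u)^2\,da\,db .
\end{equation}
This is the quadratic variation of $N(s,s)$. It is a $C^1$ function, and
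\begin{equation}\label{eq.Vp}
V'(s)=\int_{-s}^s\sigma(u(a,s))^2\,da+\int_{-s}^s\sigma(u(s,b))^2\,db .
\end{equation}

Kato's lemma \cite{K80}, like its variant in \cite{CG}, requires a
differential inequality on a whole interval. We need a version in which the
inequality may fail on exceptional sets. The statement is deterministic, and
$|\cdot|$ denotes Lebesgue measure.

\begin{lemma}\label{l.K}
Let $(T_k)_{k\in\Z}$ be a non--decreasing sequence in $[0,\infty]$ with limit
$\zeta>0$, and let $V\in C^1([0,\zeta[)$ be non--negative and non--decreasing. Let
$\delta_k>0$, $c_0>0$, $\nu\geq1$. For $m\geq2$ define
$$
\Theta_{k,m}=2^{(2\nu+2)m}\delta_k,\qquad Z_k=4^{-k}\sup_{s<T_{k+1}}V(s),
$$
$$
\mathcal B_{k,m}=\Big\{s\in[T_k,T_{k+1}[\ :\ s<T_{k-m}+\Theta_{k,m},\quad
V'(s)<c_02^{-\nu m}4^k/\delta_k\Big\}.
$$
Then, for every $k_0$,
\begin{equation}\label{eq.K}
\zeta\leq2T_{k_0}+C\sum_{k\geq k_0}
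\Big(\delta_k(1+Z_k^2)+\sum_{m\geq2}|\mathcal B_{k,m}|\Big),
\end{equation}
where $C$ depends only on $c_0$ and $\nu$.
\end{lemma}

\prf Fix $S>0$ and put $t_k=\min(T_k,S)$, $\tau_k=t_{k+1}-t_k$. Fix also an
integer $m_0\geq2\nu+4$. Given $k$, let $m$ be the least integer $\geq m_0$
for which
$$
t_{k+1}-t_{k-m}<\Theta_{k,m};
$$
it exists because $t_{k+1}\leq S$. If $\tau_k>0$, then $t_k=T_k$ and
$t_{k-m}=T_{k-m}$. So $V'\geq c_02^{-\nu m}4^k/\delta_k$ on
$[t_k,t_{k+1}[\,\setminus\mathcal B_{k,m}$. Integrating, we obtain
\begin{equation}\label{eq.tau}
\tau_k\leq|\mathcal B_{k,m}|+c_0^{-1}2^{\nu m}\delta_kZ_k
\leq|\mathcal B_{k,m}|+c_0^{-2}\delta_kZ_k^2+4^{\nu m}\delta_k .
\end{equation}
If $m=m_0$, the last term is a fixed multiple of $\delta_k$. If $m>m_0$,
minimality gives $\Theta_{k,m-1}\leq\sum_{i=0}^{m-1}\tau_{k-i}$, and therefore
$$
4^{\nu m}\delta_k=2^{2\nu+2-2m}\,\Theta_{k,m-1}
\leq\frac14\sum_{i\geq0}2^{-i}\tau_{k-i}.
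$$
Denote by $Y_k$ the expression in parentheses in \eqref{eq.K}. In both cases,
$$
\tau_k\leq CY_k+\frac14\sum_{i\geq0}2^{-i}\tau_{k-i}.
$$
We sum over $k\geq k_0$ and use $\sum_{j\in\Z}\tau_j\leq\min(\zeta,S)$. The
result is
$$
\min(\zeta,S)-t_{k_0}\leq C\sum_{k\geq k_0}Y_k+\frac12\min(\zeta,S).
$$
It remains to absorb the last term and let $S\to\infty$.\bs

We apply this lemma to the quantities \eqref{eq.Tk} and \eqref{eq.V}, with
$$
\nu=3+2\log_2D .
$$
The next lemma provides the differential inequality. Its proof uses two
martingale estimates, lemmas \ref{l.max} and \ref{l.occ}, which are proved in
the appendix.

\begin{lemma}\label{l.ineq}
There is $c_0>0$ with the following property. Let $k\geq k_0$, $m\geq2$ and
$0\leq s_0<s$. Let $\Gamma\in\mathcal G_{s_0}$ be contained in
$\{s_0\leq T_{k-m+1}\}$. Then, for every $r\geq1$,
\begin{equation}\label{eq.ineq}
\PP\Big(\Gamma\cap\big\{T_k\leq s<T_{k+1},\ V'(s)<c_02^{-\nu m}4^k/\delta_k
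\big\}\Big)\leq C_r2^{-rm}\,\PP(\Gamma).
\end{equation}
\end{lemma}

\prf We may suppose $\PP(\Gamma)>0$, and we work under
$\PP(\,\cdot\,|\,\Gamma)$. Put
$$
L=2^k,\qquad\varepsilon=2^{1-m}L,\qquad q=2^{-m/2}L^2,\qquad
E=\Gamma\cap\{T_k\leq s<T_{k+1}\}.
$$
Fix $n>(2+C_0)L$ and let $\phi$ be equal to $\sigma_n(u_n)$ outside $K_{s_0}$
and to zero in $K_{s_0}$.

On $E$ we have $|u|\leq(2+C_0)L$ in $K_s$, so $u=u_n$ there. Since
$L\geq1/C_0$, the hypotheses \eqref{eq.upper} and \eqref{eq.lower} give
\begin{equation}\label{eq.Lam}
|\phi|\leq\Lambda=C\omega(L)\qquad\text{in }K_s .
\end{equation}
The difference $N-N_\phi$ at the point $(a,b)$ is the value of $N$ at
$(\min(a,s_0),\min(b,s_0))$, or zero if the latter point is outside $\Pi$.
On $\Gamma$ we have $|N|\leq\varepsilon$ in $K_{s_0}$. As
$\varepsilon\leq L/2$, it follows that, on $E$,
\begin{equation}\label{eq.Nphi}
|u-I-N_\phi|\leq\varepsilon\ \text{ in }K_s,\qquad
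\frac L2\leq\sup_{K_s}|N_\phi|<3L .
\end{equation}

We first bound the quadratic variation from below. By \eqref{eq.Nphi} and lemma
\ref{l.max}, the inequality
\begin{equation}\label{eq.Qlow}
\int_{K_s}\phi^2\geq q
\end{equation}
holds on $E$, apart from an event of probability at most
$4\exp(-2^{m/2}/72)$.

Next we split this integral according to the size of $u$ on the two edges of
$K_s$. On $E$, define
$$
A=\{a\in[-s,s]:\ |u(a,s)|>\varepsilon\},\qquad
B=\{b\in[-s,s]:\ |u(s,b)|>\varepsilon\}.
$$
Every point $(a,b)$ of $K_s$ satisfies $(a,b)\in A\times B$, or $a\notin A$,
or $b\notin B$. Thus \eqref{eq.Lam} implies
\begin{equation}\label{eq.split}
\int_{K_s}\phi^2\leq\Lambda^2|A|\,|B|+O_1+O_2,
\end{equation}
where $O_1$ and $O_2$ are the integrals of $\phi^2$ over
$K_s\cap\{a\notin A\}$ and $K_s\cap\{b\notin B\}$.

To estimate $O_1$, consider the martingale $M(a)=N_\phi(a,s)$,
$-s\leq a\leq s$. It starts from zero, and
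$$
d\langle M\rangle(a)=\Big(\int_{-a}^s\phi(a,b)^2\,db\Big)\,da .
$$
If $a\notin A$, then $|I(a,s)+M(a)|\leq2\varepsilon$ by \eqref{eq.Nphi}. So,
on $E$,
$$
O_1\leq\int_{-s}^s\one_{\{|I(a,s)+M(a)|\leq2\varepsilon\}}\,d\langle M\rangle(a).
$$
Lemma \ref{l.occ}, with $R=(3+C_0)L$, shows that
$$
\|O_1\one_E\|_{L^{2r}}\leq C_r\varepsilon L\leq C_r2^{-m/2}q .
$$
The martingale $N_\phi(s,\cdot)$ gives the same bound for $O_2$. By
Chebyshev's inequality,
\begin{equation}\label{eq.Osmall}
O_1+O_2\leq q/2
\end{equation}
on $E$, apart from an event of probability at most $C_r2^{-rm}$.

Suppose now that $E$ occurs and that \eqref{eq.Qlow} and \eqref{eq.Osmall}
hold. Then \eqref{eq.split} gives $|A||B|\geq q/(2\Lambda^2)$. From
\eqref{eq.Vp} and \eqref{eq.lower} we obtain
$$
V'(s)\geq c\,\omega(\varepsilon)^2(|A|+|B|)
\geq2c\,\omega(\varepsilon)^2\sqrt{|A||B|}
\geq c\,\frac{\omega(\varepsilon)^2}{\Lambda}\sqrt q .
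$$
The doubling condition gives $\omega(\varepsilon)\geq(2D)^{-m}\omega(L)$.
Consequently,
$$
V'(s)\geq c_0(2D)^{-2m}2^{-m/4}L\,\omega(L)\geq c_02^{-\nu m}4^k/\delta_k
$$
for a suitable $c_0>0$. The two exceptional events have total probability at
most $C_r2^{-rm}$, which proves \eqref{eq.ineq}.\bs

\noindent\textsc{Proof of theorem \ref{teo.quant}.}
We take for $Y$ the last term in \eqref{eq.K}, with the constant $c_0$ of
lemma \ref{l.ineq}, and estimate its expectation.

The martingale $N(s,s)$ stopped at $T_{k+1}$ is bounded by $2^{k+1}$. The
Burkholder--Davis--Gundy inequality therefore gives
\begin{equation}\label{eq.Zk}
\EE Z_k^2\leq C .
\end{equation}

To estimate $\mathcal B_{k,m}$, we apply lemma \ref{l.ineq} just after the
time $T_{k-m}$. When this time is finite, let $S_j$ be the least element of
$2^{-j}\Z$ which is not smaller than $T_{k-m}$. For fixed $j$, the events
$$
\Gamma_{j,s_0}=\{S_j=s_0\leq T_{k-m+1}\},\qquad s_0\in2^{-j}\Z,\ s_0\geq0,
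$$
are disjoint, and $\Gamma_{j,s_0}\in\mathcal G_{s_0}$. If $\mathcal B_{k,m}$
is not empty, then $T_{k-m}<T_{k-m+1}<T_k<\infty$. In that case, for all large
$j$, one of the events $\Gamma_{j,s_0}$ occurs and
$\mathcal B_{k,m}\subset\,]s_0,s_0+\Theta_{k,m}[$. Fatou's lemma, Fubini's
theorem and \eqref{eq.ineq} now give
$$
\EE|\mathcal B_{k,m}|\leq\liminf_{j\to\infty}\sum_{s_0}
\int_{s_0}^{s_0+\Theta_{k,m}}C_r2^{-rm}\,\PP(\Gamma_{j,s_0})\,ds
\leq C_r2^{-rm}\Theta_{k,m}.
$$
With $r=2\nu+3$, the right side is $C2^{-m}\delta_k$. Summing over $m$ and $k$
and using \eqref{eq.Zk}, we arrive at
$\EE Y\leq C\sum_{k\geq k_0}\delta_k$.\bs

\noindent\textsc{Proof of theorem \ref{teo.blow} (a).}
For every $k_0\in\Z$, condition \eqref{eq.C0} holds with some $C_0$. By
theorem \ref{teo.quant} and \eqref{eq.conv}, $\zeta$ is almost surely finite on
the event $\{T_{k_0}<\infty\}$.

It remains to consider the event that $T_k=\infty$ for all $k\in\Z$. There
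$N$ vanishes identically, so $u=I$ in $\Pi$. Almost surely on this event, the
quadratic variation $V$ of $N(s,s)$ vanishes as well, which means that
$\sigma(I)\equiv0$. This is impossible, because $I\not\equiv0$ and
$\sigma(y)\neq0$ for $y\neq0$. So the event has probability zero.\bs

\section{Blow up in arbitrarily short time}

We now prove part (b) of theorem \ref{teo.blow}. The plan is to add a force
which makes the solution large at once, to apply theorem \ref{teo.quant}, and
to remove the force by Girsanov's theorem.

Fix $s>0$. Replacing, if necessary, $u$ by $-u$ and $\sigma(y)$ by
$-\sigma(-y)$, we may assume $u_0(0)=2\theta>0$. For $L=2^k\geq1+\|I\|$ and
$0<\rho\leq s/8$, put
$$
h=\frac{8L}{|K_\rho|}\one_{K_\rho},\qquad
\tilde I(z)=I(z)+\int_{\Delta(z)}h .
$$
The last integral is non--decreasing in $a$ and in $b$. It takes its values
in $[0,8L]$ and equals $8L$ when $a,b\geq\rho$. Hence
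$1+\|\tilde I\|\leq17L$. A tilde will mark the objects associated with
\eqref{eq.null} when $I$ is replaced by $\tilde I$.

If $\tilde T_k>s/4$, then $\tilde u\geq6L$ in the square $[s/8,s/4]^2$, so that
$$
\tilde V(\tilde T_k)\geq c\,\omega(L)^2s^2 .
$$
On the other hand, optional stopping for $\tilde N$ along the diagonal gives
$\EE\tilde V(\tilde T_k)\leq L^2$. Thus
$\PP(\tilde T_k>s/4)\leq C\delta_k^2/s^2$. Theorem \ref{teo.quant}, with
$k_0=k$ and $C_0=17$, yields
$$
\PP(\tilde\zeta>s)\leq\frac{C\delta_k^2}{s^2}+\frac Cs\sum_{j\geq k}\delta_j ,
$$
where $C$ is independent of $k$ and $\rho$. We fix $k$ so large that the right
side is at most $1/4$.

Next we fix $\rho$ so small that $I\geq3\theta/2$ in $K_\rho$ and
$$
\PP\Big(\rho<\tilde\zeta,\ \sup_{K_\rho}|\tilde N|<\theta/2\Big)\geq\frac34 .
$$
This is possible by lemma \ref{l.max}, applied to the equation truncated at a
fixed level $n>10L$, whose quadratic variation in $K_\rho$ is at most
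$C(n)\rho^2$. It follows that the event
$$
G=\{\rho<\tilde\zeta\leq s\}\cap\{\theta\leq\tilde u\leq10L\text{ in }K_\rho\}
$$
has probability at least $1/2$.

Choose a compactly supported Lipschitz function $\psi$ with $\sigma\psi=1$ on
$[\theta,10L]$. For $n>10L$, let $v_n$ be the solution of
$$
v_n(z)=I(z)+\int_{\Delta(z)}\sigma_n(v_n)\,dW
+\int_{\Delta(z)}\sigma_n(v_n)\psi(v_n)h\,da\,db .
$$
The field $\tilde u_n$ satisfies the same equation at every point $z$ such
that $\theta\leq\tilde u_n\leq10L$ in $\Delta(z)\cap K_\rho$. Taking the
indicator of this condition as the cut--off $\chi$ in \eqref{eq.uniq}, we see
that $v_n=\tilde u_n$ on $G$. In particular,
$$
\PP\Big(\sup_{K_s}|v_n|\geq n\Big)\geq\frac12 .
$$

By Girsanov's theorem, $dW+\psi(v_n)h\,da\,db$ is a white noise under an
equivalent probability $\PP_n$. Under $\PP_n$, the field $v_n$ has the law
that $u_n$ has under $\PP$. Moreover,
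$$
\int\Big(\frac{d\PP}{d\PP_n}\Big)^2d\PP_n\leq
\exp\Big(\sup\psi^2\int h^2\Big)=C_2,
$$
and $C_2$ does not depend on $n$. The Cauchy--Schwarz inequality gives
$$
\frac14\leq C_2\,\PP\Big(\sup_{K_s}|u_n|\geq n\Big).
$$
As $n\to\infty$, the events on the right decrease to $\{\zeta\leq s\}$. Hence
$\PP(\zeta\leq s)\geq1/(4C_2)$, and the proof of theorem \ref{teo.blow} is
complete.\bs

\section{Appendix}

We prove the two estimates used in section \ref{sec.as}. Standard facts on
continuous martingales can be found in \cite{RY}. The first estimate is a
maximal inequality in the plane, localized by the quadratic variation. The
reduction to one--parameter martingales by means of a stopping domain is
the device of Walsh \cite{W79}.

\begin{lemma}\label{l.max}
Let $\phi$ be admissible and vanish in $K_{s_0}$, $s_0\geq0$. Let
$\Gamma\in\mathcal G_{s_0}$ have positive probability. Then, for $s,R,q>0$,
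$$
\PP\Big(\sup_{K_s}|N_\phi|\geq R,\ \int_{K_s}\phi^2\leq q\ \Big|\ \Gamma\Big)
\leq4\exp\Big(-\frac{R^2}{18q}\Big).
$$
\end{lemma}

\prf Consider the relatively open subset
$$
\mathcal D=\Big\{z\in K_s:\ \sup_{\Delta(z)}|N_\phi|<R\Big\}
$$
of $K_s$. If $z\in\mathcal D$, then $\Delta(z)\subset\mathcal D$. The field
$\phi\one_{\mathcal D}$ is admissible; let $X=N_{\phi\one_{\mathcal D}}$.

We apply the local property at rational points and then use continuity. This
shows that $X=N_\phi$ in the closure of $\mathcal D$. If
$(a,b)\in K_s\setminus\mathcal D$, the rectangle $[a,s]\times[b,s]$ does not
meet $\mathcal D$, and in the same way we get
\begin{equation}\label{eq.rect}
X(a,b)=X(a,s)+X(s,b)-X(s,s).
\end{equation}
Indeed, such a point with $a,b<s$ is a limit from above of rational points
outside $\mathcal D$, while \eqref{eq.rect} is trivial if $a=s$ or $b=s$.

Suppose that $\sup_{K_s}|N_\phi|\geq R$. Among the points of $K_s$ where
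$|N_\phi|\geq R$, choose one, $z_*$, which minimizes $a+b$. It is not on the
initial line, and all the other points of $\Delta(z_*)$ belong to $\mathcal D$.
So $z_*$ lies in the closure of $\mathcal D$ but not in $\mathcal D$. Hence
$|X(z_*)|\geq R$, and \eqref{eq.rect} shows that one of the two martingales
$X(\cdot,s)$, $X(s,\cdot)$ reaches $R/3$ in absolute value. Each of them has
quadratic variation at most $\int_{K_s}\phi^2$. The claim follows from the
inequality
$$
\PP\big(\sup|M|\geq y,\ \langle M\rangle\leq q\big)\leq2e^{-y^2/2q},
$$
valid for every continuous martingale $M$ starting from zero.\bs

The second estimate bounds the quadratic variation that a martingale can
accumulate near a given curve of bounded variation.

\begin{lemma}\label{l.occ}
Let $M$ be a continuous martingale on a compact interval, starting from zero.
Let $f$ be a deterministic continuous function on that interval, with total
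variation at most $R$. For $\varepsilon>0$ put
$$
O=\int\one_{\{|f+M|\leq\varepsilon\}}\,d\langle M\rangle .
$$
Then, for every $r\geq2$,
$$
\big\|O\,\one_{\{\sup|M|<R\}}\big\|_{L^r}\leq C_r\,\varepsilon R .
$$
\end{lemma}

\prf Stopping $M$ when $|M|$ reaches $R$ does not change $O$ on the event in
question, so we may assume $|M|\leq R$. The function
$\varphi(y)=\sqrt{\varepsilon^2+y^2}$ is convex and satisfies
$$
|\varphi'|\leq1,\qquad
\varphi''(y)\geq\frac1{3\varepsilon}\quad\text{for }|y|\leq\varepsilon .
$$
Apply It\^o's formula to $\varphi(f+M)$. The increment of this process is at
most $2R$, and the integral with respect to $df$ is at most $R$ in absolute
value. Therefore
$$
\frac O{6\varepsilon}\leq3R+\Big|\int\varphi'(f+M)\,dM\Big| .
$$
Using the Burkholder--Davis--Gundy inequalities in both directions, we find
$$
\Big\|\int\varphi'(f+M)\,dM\Big\|_{L^r}
\leq C_r\big\|\langle M\rangle^{1/2}\big\|_{L^r}
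\leq C_r'\big\|\sup|M|\big\|_{L^r}\leq C_r'R,
$$
and the lemma is proved.\bs

\end{document}
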